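\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\ar}{\operatorname{ar}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Restriction for negatively curved surfaces]{The restriction conjecture for negatively curved surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
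We prove Stein's restriction conjecture in the full range $p>3$ for the hyperbolic paraboloid, and more generally for every compact smooth surface of negative Gaussian curvature in $\R^3$. The best earlier range was $p>22/7$. The proof uses the Kakeya theorem of Wang and Zahl and the critical local smoothing estimate for the wave equation in three space dimensions, recently obtained by OpenAI.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $S$ be a compact piece of a smooth surface in $\R^3$, with surface measure $\sigma$. In this dimension, Stein's restriction conjecture reads as follows.

\begin{conjecture}\label{conj}
If the Gaussian curvature of $S$ vanishes nowhere, then $\|\widehat{fd\sigma}\|_{L^p(\R^3)}\lesssim\|f\|_{L^p(S)}$ for every $p>3$.
\end{conjecture}

For positive curvature, Wang and Wu \cite{WW} reached $p>22/7$, and the full range was obtained in the preprints \cite{O1,O2}. Negative curvature is harder, because the surface may contain line segments, along which $\ell^2$ decoupling fails. For the hyperbolic paraboloid $\mathbb H=\{(\xi_1,\xi_2,\xi_1\xi_2)\}$, Lee \cite{Lee} and Vargas \cite{Va} proved $p>10/3$. Cho and Lee \cite{CL} proved $p>13/4$, and this was extended to all negatively curved surfaces in \cite{BMV,GO}. Demeter and Wu \cite{DW} then found a bilinear refined decoupling inequality for $\mathbb H$ and deduced $p>22/7$. Guo, Liu and Xi \cite{GLX} obtained the same exponent for all negatively curved surfaces. To our knowledge this is the best range so far.

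We prove the full range.

\begin{theorem}\label{main}
Let $S$ have negative Gaussian curvature. If $p>3$ and $p>2q'$, then
\begin{equation}\label{ext}
\|\widehat{fd\sigma}\|_{L^p(\R^3)}\lesssim\|f\|_{L^q(S)}.
\end{equation}
In particular, \eqref{ext} holds for $q=p>3$.
\end{theorem}

Together with \cite{O2}, this settles Conjecture \ref{conj}.

Craig and Stovall \cite[Theorem 1.2]{CS} consider a class of negatively curved surfaces that includes the real analytic ones. They show that if $p_0>3$ and \eqref{ext} holds for $p>\max(p_0,2q')$, then it also holds for $p=2q'>p_0$. We therefore obtain every conjectured pair of exponents for these surfaces.

\begin{corollary}
If $S$ is real analytic and negatively curved, then \eqref{ext} holds whenever $p>3$ and $p\ge2q'$.
\end{corollary}

We do not reach the line $p=2q'$ for general smooth surfaces, and we make no claim in higher dimensions.

\subsection{The two inputs}
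The proof uses the following two theorems as black boxes. The first is the main result of a recent preprint; see also the exposition \cite{XW}.

\begin{theorem}[Local smoothing, {\cite[Theorem 1.1]{O3}}]\label{LS}
For every $\e>0$,
$$\|e^{it|D|}F\|_{L^3(\R^3\times[1,2])}\lesssim_\e\|(1-\Delta)^{\e/2}F\|_{L^3(\R^3)}.$$
\end{theorem}

\begin{theorem}[Kakeya, \cite{WZ}; see {\cite[Theorem 1.1]{GWZ}}]\label{Kak}
For every $\e>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $\mathbb T$ be a set of $\delta$-tubes in $\R^3$ with $\sum_{T\subset\mathcal K}|T|\le\delta^{-\eta}|\mathcal K|$ for all convex sets $\mathcal K$. If $Y(T)\subset T$ and $|Y(T)|\ge\delta^\eta|T|$, then $|\bigcup Y(T)|\ge\delta^\e\sum|T|$.
\end{theorem}

\subsection{The local estimate}
Fix $d\ge2$. A pair $(\vp,f)$ is {\bf admissible} with constant $\Lambda$ if $\vp$ is a real polynomial on $\R^2$ of degree at most $d$ with coefficients bounded by $\Lambda$, and $f\in L^3$ is supported in $\{|\xi|\le\Lambda,\ \det D^2\vp\le-1/\Lambda\}$. Write
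$$Ef(x,t)=E_\vp f(x,t)=\int e^{i(x\cdot\xi+t\vp(\xi))}f(\xi)\,d\xi .$$
Theorem \ref{main} follows by standard reductions from the next result.

\begin{theorem}\label{local}
For all admissible pairs, $R\ge1$ and $\e>0$,
$$\int_{|t|\le R}\|Ef(t)\|_{L^3(\R^2)}^3\,dt\lesssim_{\e,d,\Lambda}R^\e\|f\|_3^3 .$$
\end{theorem}

We measure the concentration of $Ef(t)$ at time scale $r$ by a functional $\Phi_r$, built from planks in phase space. It is comparable to $\|Ef(t)\|_3^3$ when $r=1$, and it is easy to bound when $r=R$. Three mechanisms connect these two scales.
\begin{enumerate}
\item Bilinear refined decoupling takes us from $r=1$ to a small power of $R$.
\item Planks that are small, or nearly aligned with a null direction, are rescaled.
\item Each remaining plank is so long that only the dispersion across it matters. One-dimensional dispersion does not see the sign of the Gaussian curvature. We may therefore replace $Ef$ by a family of \emph{elliptic} Schr\"odinger waves, and these are controlled by Theorem \ref{LS}.
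\end{enumerate}

Several ideas are borrowed. Testing position and velocity against a common ellipse, and propagating the quantity $\text{mass}\times\text{capacity}^{1/2}$, come from \cite{O1}. So does the principle that a packet cannot lie in heavy planks of very different orientations. We use none of the theorems of \cite{O1}. Proposition \ref{dec} is a weighted form of the bilinear refined decoupling of \cite{DW,GLX}, whose linear ancestor is in \cite{GIOW}. We include a short proof, based on the two orthogonality steps of \cite{DW}. Flat lines are modelled on the bad lines of \cite{GO}. The main new points are the transference in Section \ref{sec4}, the pointwise choice of scale in Proposition \ref{gain}, and the induction that combines them.

\medskip\noindent{\bf Notation:}
Implicit constants may depend on $d$, $\Lambda$ and on the parameter $\beta$ introduced below. Exponents never depend on $\Lambda$. We write $A\lessapprox B$ if $A\le C_\e R^\e B$ for all $\e>0$. The spectrum of a function is the support of its Fourier transform. Quotients $0/0$ are read as $0$.

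\section{Planks and rescaling}

All our estimates concern powers of seminorms of $f$. After cutting $f$ into $O(1)$ pieces, we may thus assume that it is supported in a disc $U$ so small that $D^2\vp$ is nearly constant on $10U$. Then $\det D^2\vp\sim-1$ and $\nabla\vp$ is bi-Lipschitz on $10U$. A {\bf solution} is a function $u(t)=e^{it\vp(D)}g$, where $g\in L^2(\R^2)$ has spectrum in $3U$.

A unit vector $n$ is {\bf null} at $\xi$ if $\partial_n^2\vp(\xi)=0$. There are two null directions at each point, and $|\partial_n^2\vp(\xi)|$ is comparable to the angle between $n$ and the nearer one.

\subsection{Local averages}
For $Z\ge1$ put
$$W_Z(x)=Z^{-2}(1+|x|/Z)^{-10},\qquad A_Zu(x,t)=(|u(t)|^2*W_Z)(x).$$
The weight \emph{adapted} to a rectangle is the corresponding affine image of $W_1$, with the same integral. Note that $W_Z*W_N\sim W_N$ for $Z\le N$.

Split a solution as $u=\sum u_\theta$, using a smooth partition of unity subordinate to the grid of $Z^{-1}$-squares $\theta$, with centers $\xi_\theta$. We have the standard estimates
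\begin{gather}
|u_\theta|^2\lesssim A_Zu_\theta,\qquad \sum_\theta A_Zu_\theta\sim A_Zu,\label{orth}\\
A_Zu_\theta(x+y-t'\nabla\vp(\xi_\theta),t+t')\lesssim(1+|y|/Z+|t'|/Z^2)^C A_Zu_\theta(x,t).\label{slow}
\end{gather}
Here \eqref{orth} is local $L^2$ orthogonality. By affine invariance it also holds for a grid of rectangles and the weight adapted to the dual rectangle. Inequality \eqref{slow} follows from the decay of the kernel of $e^{it'\vp(D)}$ localized to $\theta$. In particular, $A_Zu$ is essentially constant on $Z$-balls in $\R^3$, and $|u|^2\lesssim A_1u\lesssim Z^2A_Zu$.

\subsection{The plank functional}
Fix a real $\chi\in C_c^\infty(B(0,1))$, normalized so that
$$V_rg(x,\xi)=\int e^{ix\cdot\zeta}\,\widehat g(\zeta)\,r^{1/2}\chi(r^{1/2}(\zeta-\xi))\,d\zeta$$
is an isometry from $L^2(\R^2)$ into $L^2(\R^4)$. Thus $V_r^*V_r=I$. The $x$-marginal of $|V_rg|^2$ is $|g|^2*p_r$, where $p_r$ is a Schwartz probability density at scale $r^{1/2}$. The $\xi$-marginal is a constant times an average of translates of $|\widehat g|^2$.

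\begin{definition}
Let $\cE$ be an ellipse centered at the origin, with semi-axes $a\ge b\ge r^{-1/2}$. An {\bf $r$-plank} is a set
$$P=\{(x,\xi):\ x\in x_0+r\cE,\ \nabla\vp(\xi)\in v_0+\cE\}.$$
Its {\bf area} is $\ar(P)=r^2|\cE|$, and $n_P$ is the direction of the short axis of $\cE$. Let $\cP$ be a family of planks, or of subsets of planks; a subset keeps the area of its plank. For $w\ge0$ on $\R^4$ put
$$\Phi_\cP(w)=\sup\Big\{\sum_j\frac{\|w_j\|_1^{3/2}}{\ar(P_j)^{1/2}}:\ P_j\in\cP,\ w_j\ge0\text{ vanishes off }P_j,\ \sum_jw_j\le w\Big\}.$$
We write $\Phi_r(g)=\Phi_\cP(|V_rg|^2)$ when $\cP$ consists of all $r$-planks.
\end{definition}

Write $w_j=\alpha_jw$ with $\sum\alpha_j\le1$. This shows that $\Phi_\cP^{2/3}$ is sublinear in $w$, and that $g\mapsto\Phi_\cP(|V_rg|^2)^{1/3}$ is a seminorm. Also, if each member of $\cP$ is covered by $O(1)$ members of $\bigcup_i\cP_i$ of comparable area, then $\Phi_\cP\lesssim\sum_i\Phi_{\cP_i}$.

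\begin{lemma}\label{basic}
Let $u=Ef$ and $r\ge1$.
\begin{enumerate}
\item[(a)] $\Phi_r(g)\lesssim\|g\|_3^3$. If $W$ is adapted to a rectangle contained in $Cr\cE$ for every member of $\cP$, then $\Phi_\cP(|V_rg|^2)\lesssim\||g|^2*W\|_{3/2}^{3/2}$.
\item[(b)] $\|A_ru(t)\|_{3/2}^{3/2}\lesssim\Phi_r(u(t))$. In particular, $\|u(t)\|_3^3\lesssim\Phi_1(u(t))$.
\item[(c)] For large $r$, $\Phi_r(u(t))\lesssim r^{-1}\|f\|_3^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_j$ be the $x$-marginal of $w_j$, so that $\sum m_j\le|g|^2*p_r$. A fixed fraction of the mass of $m_j*W$ lies in a set of measure $O(\ar(P_j))$. By H\"older's inequality, the $j$th term in $\Phi_\cP$ is $\lesssim\int(m_j*W)^{3/2}$. Summing gives the second claim in (a). Omitting $W$ gives the first.

For (c), argue in the same way with the $\xi$-marginals, which live on sets of measure $O(r^{-2}\ar(P_j))$. For (b), take $\cE=B(0,C)$ and restrict $|V_ru(t)|^2$ to the sets $q\times\R^2$, where $q$ runs over a grid of $r$-squares.
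\end{proof}

Fix $0<\beta<1/10$. Let $\Gamma$ be the infimum of all $\gamma$ with the following property: for each $\Lambda$,
\begin{equation}\label{Gamma}
\int_{|t|\le R}\Phi_r(Ef(t))\,dt\lesssim R^{\gamma}r^{-\beta}\|f\|_3^3
\end{equation}
holds for all $1\le r\le R$ and all admissible pairs with constant $\Lambda$. By modulating $f$, the time interval may be translated. Since $\|Ef(t)\|_3\lesssim\|f\|_3$, $\Gamma$ is finite. We will prove that $\Gamma\le2\beta$. Seeking a contradiction, {\bf we assume from now on that $\Gamma>2\beta$}.

\subsection{Flat boxes}
Let $\rho$ be small. A line with direction $n$ that meets $3U$ is {\bf $\rho$-flat} if $|\partial_n^2\vp|\le C\rho$ on its intersection with $10U$. Choose a maximal $\rho$-separated family of such lines. Let $\cF_\rho$ consist of their $C'\rho$-neighborhoods in $3U$, called strips, together with the grid $\rho$-squares that meet $2U$.

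\begin{lemma}\label{flat}
The $O(\rho)$-neighborhoods of the members of $\cF_\rho$ have bounded overlap. For every unit vector $n$ and $c\in\R$, the set
$$Y(n,c)=\{\xi\in2U:\ |\partial_n\vp(\xi)-c|\le\rho^d,\ |\partial_n^2\vp(\xi)|\le\rho^d\}$$
is covered either by $O(1)$ squares of $\cF_\rho$, or by one strip of $\cF_\rho$ whose direction is within $O(\rho)$ of $n$.
\end{lemma}

\begin{proof}
A flat line passing within $O(\rho)$ of $\xi$ has direction within $O(\rho)$ of a null direction at $\xi$. This gives the bounded overlap.

Take coordinates with $n=e_2$, and suppose that $Y=Y(n,c)$ is nonempty. Then $|\partial_1\partial_2\vp|\sim1$ on $10U$. Hence $\{\partial_2\vp=c\}\cap3U$ is a graph over the $\xi_2$ axis, with slope $-\partial_2^2\vp/\partial_1\partial_2\vp$. The part of this graph where $|\partial_2^2\vp|\lesssim\rho^d$ is semialgebraic of bounded complexity. It therefore consists of $O(1)$ arcs, and $Y$ lies within $O(\rho^d)$ of them.

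If all these arcs have length $O(\rho)$, we are done. Otherwise the graph stays within $O(\rho^d)$ of a segment $\{y\}\times I$ with $|I|=\rho$. The polynomial $\partial_2\vp(y,\cdot)-c$ has degree less than $d$ and is $O(\rho^d)$ on $I$, so its coefficients are $O(\rho)$. Thus the line $\xi_1=y$ is $\rho$-flat. Since $|\partial_1\partial_2\vp|\sim1$, the set $Y$ lies within $O(\rho)$ of this line.
\end{proof}

Let $\omega\in\cF_\rho$. If $\omega$ is a square, let $\xi_\omega$ be its center and $M=\rho I$. If $\omega$ is a strip with direction $n$, take $\xi_\omega$ on its central line and $M=\operatorname{diag}(\rho,1)$ in the basis $(n^\perp,n)$. Put $J=\det M\le\rho$ and
$$\psi(\xi')=J^{-1}\big(\vp(\xi_\omega+M\xi')-\vp(\xi_\omega)-\nabla\vp(\xi_\omega)\cdot M\xi'\big).$$
By flatness, $\psi$ has bounded coefficients. Also $\det D^2\psi(\xi')=\det D^2\vp(\xi_\omega+M\xi')$.

Let $f_\omega$ be the restriction of $f$ to any set lying within $O(\rho)$ of $\omega$, and let $f'=f_\omega(\xi_\omega+M\,\cdot)$. Then $(\psi,f')$ is admissible with constant $O(1)$, and
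\begin{equation}\label{change}
|Ef_\omega(x,t)|=J\,\big|E_\psi f'\big(M(x+t\nabla\vp(\xi_\omega)),Jt\big)\big|,\qquad\|f_\omega\|_3^3=J\|f'\|_3^3 .
\end{equation}
By \eqref{Gamma} with $r=1$ and Lemma \ref{basic}(b),
\begin{equation}\label{resc}
\int_{|t|\le R}\|Ef_\omega(t)\|_3^3\,dt\lessapprox(JR)^\Gamma\|f_\omega\|_3^3\qquad\text{if }JR\ge1 .
\end{equation}

\begin{lemma}\label{rescale}
Let $r\le R$ be large.
\begin{enumerate}
\item[(a)] Let $r^{-1/2}\le\lambda\ll1$, and let $\cP$ consist of the $r$-planks with $a\le\lambda$. Then
$$\int_{|t|\le R}\Phi_\cP(|V_rEf(t)|^2)\,dt\lessapprox(\lambda^2R)^\Gamma\|f\|_3^3.$$
\item[(b)] Let $r^{-1/4}\le\rho^d\ll1$. Let $\cP$ consist of the sets $P\cap\{|\partial^2_{n_P}\vp(\xi)|\le\rho^d\}$, where $P$ is an $r$-plank with $b\le\rho^d$ and $a\ge(\rho r)^{-1/2}$. Then
$$\int_{|t|\le R}\Phi_\cP(|V_rEf(t)|^2)\,dt\lessapprox\rho^{\beta}R^\Gamma r^{-\beta}\|f\|_3^3.$$
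\end{enumerate}
\end{lemma}

\begin{proof}
(a) On such a plank, $V_rEf(t)$ depends only on the restriction of $f$ to a bounded dilate of one grid $\lambda$-square. Apply Lemma \ref{basic}(a) and \eqref{resc} to each square, and sum.

(b) By Lemma \ref{flat}, each member of $\cP$ is covered by $O(1)$ sets $P\cap\{\xi\in\omega\}$, with $\omega\in\cF_\rho$. Fix $\omega$, and let $\cP_\omega$ be the family of sets assigned to it. On these sets we may replace $f$ by its restriction $f_\omega$ to the $\rho$-neighborhood of $\omega$. Put $g=Ef_\omega(t)$.

The rescaling changes the shape of the window, so we first compare two windows. Let $\chi_1$ be the $L^2$-normalized window of $V_r$. Let $\chi_2$ be the normalized window whose Fourier transform is proportional to $\chi((Jr)^{1/2}M^{-1}\cdot)$. Write $S_ig$ for the analogue of $|V_rg|^2$ formed with $\chi_i$.

The spatial extent of $\chi_2$ is $r\cE_0$, where $\cE_0=(J/r)^{1/2}M^{-1}B(0,1)$. Near $\omega$, shifting $\xi$ by a frequency of $\chi_2$ moves $\nabla\vp$ by an element of $C\cE_0$, because $D^2\psi$ is bounded. For a square, $\cE_0=B(0,r^{-1/2})$. For a strip with direction $n$, the ellipse $\cE_0$ has semi-axes $(\rho r)^{-1/2}$ along $n^\perp$ and $(\rho/r)^{1/2}$ along $n$, and $n_P$ is within $O(\rho)$ of $n$. In both cases $\cE_0\subset C\cE$ for every member of $\cP_\omega$.

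By Moyal's formula \cite[Chapter 1]{Fo}, $S_ig$ is the convolution of the Wigner function of $g$ with the reflected Wigner function of $\chi_i$. Consequently
$$S_1g*S_2\chi_1=S_2g*S_1\chi_1 .$$
Both $S_2\chi_1$ and $S_1\chi_1$ are probability densities. Let $\cP'$ and $\cP''$ be the families of all planks whose ellipse is a suitable bounded dilate of one occurring in $\cP_\omega$. If $w_j$ lives on a member of $\cP_\omega$, then half of the mass of $w_j*S_2\chi_1$ lies in the corresponding dilated plank. Hence
$$\Phi_{\cP_\omega}(S_1g)\lesssim\Phi_{\cP'}(S_1g*S_2\chi_1)=\Phi_{\cP'}(S_2g*S_1\chi_1)\lesssim\Phi_{\cP''}(S_2g).$$
The last step uses sublinearity. Indeed, $S_1\chi_1$ is supported in $|\xi|\le2r^{-1/2}$, and such translations, with any shift in $x$, map a member of $\cP'$ into a member of $\cP''$.

Under \eqref{change}, $S_2g$ becomes $J|V_{Jr}E_\psi f'(Jt)|^2$. A member of $\cP''$ becomes a $Jr$-plank for $\psi$, with ellipse $J^{-1}M\cE\supset B(0,(Jr)^{-1/2})$, and its area is multiplied by $J$. So $\Phi_{\cP''}(S_2g)\le J^2\Phi_{Jr}(E_\psi f'(Jt))$. By \eqref{Gamma}, the time integral of this is $\lessapprox(JR)^\Gamma(Jr)^{-\beta}\|f_\omega\|_3^3$. Now sum over $\omega$ and use $J^{\Gamma-\beta}\le\rho^\beta$.
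\end{proof}

\section{Bilinear refined decoupling}

\subsection{A weighted inequality}
The following is the separation condition of \cite{Lee}.

\begin{definition}
Sets $\tau_1,\tau_2\subset3U$ are {\bf $\iota$-transverse} if the following holds for all $\xi_i\in\tau_i$. We have $|\xi_1-\xi_2|\ge\iota$, and the unit vector $n$ orthogonal to $\nabla\vp(\xi_1)-\nabla\vp(\xi_2)$ satisfies $|\partial_n^2\vp(\xi_i)|\ge\iota$ for $i=1,2$.
\end{definition}

\begin{proposition}\label{dec}
Let $Z\ge2$ and $0<\iota<1$. Let $\mu>0$ be a weight on $\R^3$ with $\mu(z)\lesssim\mu(z')(1+|z-z'|/Z^2)^C$. Assume one of the following.
\begin{enumerate}
\item[(a)] The solutions $u_1,u_2$ have $\iota$-transverse spectra, and $D=A_Zu_1+A_Zu_2$.
\item[(b)] $u_1=u_2$ is a solution and $D=A_Zu_1$. Its spectrum lies in an $O(Z^{-1/2})\times O(Z^{-1})$ rectangle, with long direction $n$, on which $|\partial_n^2\vp|\ge\iota$.
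\end{enumerate}
Then for every $\e>0$,
$$\int_{\R^3}\frac{|u_1u_2|^2}{D}\,\mu\lesssim_\e\iota^{-C_\e}Z^\e\int_{\R^3}D\mu .$$
\end{proposition}

\begin{proof}
Let $K=Z^{\e/100}$, with $\e$ small. Since $|u_i|^2\lesssim Z^2D$, we may assume that $Z$ is large and $\iota\ge K^{-1/2}$. Split the solutions into pieces $u_\theta$ as in \eqref{orth}. We identify a set $\sigma$ of squares $\theta$ with the set of their centers, and write
$$u_\sigma=\sum_{\theta\in\sigma}u_\theta,\qquad D_\sigma=\sum_{\theta\in\sigma}A_Zu_\theta,\qquad I(\sigma,\sigma')=\int\frac{|u_\sigma u_{\sigma'}|^2}{D_{\sigma\cup\sigma'}}\,\mu .$$
Call $(\sigma,\sigma')$ \emph{terminal} if $\sigma\cup\sigma'$ has diameter $O(K/Z)$. In that case \eqref{orth} gives
\begin{equation}\label{term}
I(\sigma,\sigma')\lesssim K^4\int D_{\sigma\cup\sigma'}\,\mu .
\end{equation}
For $K/Z\le\lambda\lesssim1/K$, call $(\sigma,\sigma')$ a \emph{$\lambda$-pair with direction $\ell$} if:
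\begin{itemize}
\item $\sigma\cup\sigma'$ lies in an $O(\lambda)\times O(\lambda/K)$ rectangle with long direction $\ell$;
\item $\sigma$ and $\sigma'$ are separated by $\gtrsim\lambda$ in the direction $\ell$;
\item $|\partial_\ell^2\vp|\gtrsim\iota$ on the rectangle.
\end{itemize}

\step{Step 1: Whitney decomposition.}
Let $\alpha$ have diameter $O(1/K)$, and let $|\partial_\ell^2\vp|\gtrsim\iota$ on $\alpha$. Take a Whitney decomposition of $\alpha\times\alpha$ into products of $\lambda$-squares at distance $\sim\lambda$, stopping with terminal pairs at scale $K/Z$. Cut each $\lambda$-square into strips of width $\lambda/K$ parallel to $\ell$. Keep the terminal pairs, and the pairs of strips whose offset in the direction $\ell^\perp$ is at most $C_1\lambda/K$. The pairs we keep are the \emph{children} of $(\alpha,\ell)$.

Each child is terminal or is a $\lambda$-pair with $\lambda\lesssim\operatorname{diam}\alpha$. Each $\theta$ occurs in $O(\log Z)$ children. Put
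$$G_\alpha=\sum_{\text{children}}u_\sigma\overline{u_{\sigma'}} .$$
Every spatial frequency $\zeta$ of a discarded product satisfies
\begin{equation}\label{disc}
|\zeta\cdot\ell^\perp|\gtrsim C_1(|\zeta|/K+1/Z).
\end{equation}

\step{Step 2: orthogonality across a pair.}
Let $K/Z\le\lambda\lesssim1$. Suppose that $\sigma$ and $\sigma'$ are partitioned into sets $\alpha$ and $\alpha'$ of diameter $O(\lambda/K)$. Suppose also that for some unit vector $\ell$ we have $|\partial_\ell^2\vp|\gtrsim\iota$ on $\sigma\cup\sigma'$, and
\begin{equation}\label{conjugate}
|\xi-\xi'|\sim\lambda,\qquad|\ell\cdot(\nabla\vp(\xi)-\nabla\vp(\xi'))|\lesssim\lambda/K\qquad(\xi\in\sigma,\ \xi'\in\sigma').
\end{equation}
Fix $\xi_0\in\sigma$. Tile $\R^3$ by $Z\times Z\times Z/\lambda$ tubes $Q$ parallel to $(-\nabla\vp(\xi_0),1)$, with centers $z_Q$. Let $w_Q=|\psi_Q|^2$, where $\psi_Q$ is a Schwartz function adapted to $Q$, with spectrum in the dual box and $|\psi_Q|\ge1$ on $Q$.

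The space-time frequencies of $|u_\alpha|^2$ have the form $(\zeta,\zeta\cdot p)$, with $p$ within $O(\lambda/K)$ of $\nabla\vp(\alpha)$. Such a frequency interacts against $w_Q$ with a frequency $(\zeta',\zeta'\cdot p')$ of $|u_{\alpha'}|^2$ only if $|\zeta-\zeta'|\lesssim1/Z$ and $|\zeta\cdot(p-p')|\lesssim\lambda/Z$. By \eqref{conjugate}, this forces $|\zeta\cdot\ell^\perp|\lesssim|\zeta|/K+1/Z$, and likewise for $\zeta'$. Comparing with \eqref{disc} for large $C_1$, we get
$$\int|u_\alpha u_{\alpha'}|^2w_Q=\int G_\alpha\overline{G_{\alpha'}}\,w_Q\le\|G_\alpha\|_{L^2(w_Q)}\|G_{\alpha'}\|_{L^2(w_Q)} .$$
Let $(\sigma_1,\sigma_1')$ run over the children of all the $(\alpha,\ell)$ and $(\alpha',\ell)$. The triangle inequality and Cauchy--Schwarz give
\begin{align*}
\sum_{\alpha,\alpha'}\int|u_\alpha u_{\alpha'}|^2w_Q&\le\Big(\sum\|u_{\sigma_1}u_{\sigma_1'}\|_{L^2(w_Q)}\Big)^2\\
&\lesssim(\log Z)\,D_{\sigma\cup\sigma'}(z_Q)\sum\frac{\int|u_{\sigma_1}u_{\sigma_1'}|^2w_Q}{D_{\sigma_1\cup\sigma_1'}(z_Q)} .
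\end{align*}
By \eqref{slow} and the hypothesis on $\mu$, the functions $D_{\sigma\cup\sigma'}$, $D_{\sigma_1\cup\sigma_1'}$ and $\mu$ are essentially constant on $Q$. Away from $Q$ they change at most polynomially. Hence
\begin{equation}\label{across}
\sum_Q\frac{\mu(z_Q)}{D_{\sigma\cup\sigma'}(z_Q)}\sum_{\alpha,\alpha'}\int|u_\alpha u_{\alpha'}|^2w_Q\lesssim(\log Z)\sum I(\sigma_1,\sigma_1').
\end{equation}

\step{Step 3: orthogonality along a pair.}
Let $(\sigma,\sigma')$ be a $\lambda$-pair with direction $\ell_0$. Cut $\sigma$ and $\sigma'$ into pieces $\alpha,\alpha'$ of length $\lambda/K$. Let $H=D^2\vp(\xi_0)$, and let $\ell$ be a unit vector orthogonal to $H\ell_0$. Then \eqref{conjugate} holds. Moreover,
$$\langle H\ell,\ell\rangle=\frac{\det H}{|H\ell_0|^2}\langle H\ell_0,\ell_0\rangle,$$
so $|\partial_\ell^2\vp|\gtrsim\iota$ on $\sigma\cup\sigma'$. Thus Step 2 applies.

We claim that the spectra of the functions $u_\alpha u_{\alpha'}\psi_Q$ overlap $O(\iota^{-C})$ times. Suppose that frequencies $\xi_1,\xi_2$ from $\sigma$ and $\xi_1',\xi_2'$ from $\sigma'$ produce a common point. Then $\zeta=\xi_1-\xi_2$ satisfies
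$$\zeta=\xi_2'-\xi_1'+O(1/Z),\qquad|\zeta\cdot(p-p')|\lesssim\lambda/Z,$$
where $p,p'$ are the averages of $\nabla\vp$ over $[\xi_1,\xi_2]$ and $[\xi_1',\xi_2']$. Now $\zeta=y\ell_0+O(\lambda/K)$ for some $y\in\R$, and $p-p'=y'H\ell_0+O(\lambda/K)$ with $|y'|\sim\lambda$. Therefore $|y|\lesssim\iota^{-1}\lambda/K$, which proves the claim.

By Plancherel's theorem, $I(\sigma,\sigma')$ is at most $O(\iota^{-C})$ times the left side of \eqref{across}. So
$$I(\sigma,\sigma')\lesssim\iota^{-C}(\log Z)\sum I(\sigma_1,\sigma_1').$$
The scale drops by a factor $\gtrsim K$ at each generation, so after $O(1/\e)$ generations all pairs are terminal. The constants in the definition of a pair deteriorate only boundedly many times. By \eqref{term}, every terminal pair and every $\lambda$-pair satisfies
\begin{equation}\label{pair}
I(\sigma,\sigma')\lesssim_\e(\iota^{-1}\log Z)^{C_\e}K^4\int D_{\sigma\cup\sigma'}\,\mu .
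\end{equation}

\step{Step 4: conclusion.}
In case (a), cut the two spectra into $O((K/\iota)^2)$ sets of diameter $\iota/K$. By transversality, each resulting pair satisfies the hypotheses of Step 2 with the trivial partitions and some $\lambda\gtrsim\iota$. Apply \eqref{across} and then \eqref{pair}.

In case (b), apply Step 1 to the whole spectrum, with $\ell=n$. Nothing is discarded, so $|u_1|^2=G_\alpha$. By Cauchy--Schwarz, $\int|u_1|^4\mu/D\lesssim(\log Z)\sum I(\sigma,\sigma')$. Again apply \eqref{pair}.
\end{proof}

\subsection{A gain at the unit scale}

\begin{proposition}\label{gain}
There is $c_1>0$ such that $\int_{|t|\le R}\|Ef(t)\|_3^3\,dt\lesssim R^{\Gamma-c_1}\|f\|_3^3$.
\end{proposition}

\begin{proof}
We may assume that $R$ is large.

\step{Step 1: transverse pieces.}
Let $u_i=E(f1_{\tau_i})$, where $\tau_1,\tau_2$ are $\iota$-transverse. Put $H=|u_1u_2|$ and $A_N=A_Nu_1+A_Nu_2$. Let $N_j=R^{2^{-j}}$ and $j_0=\lceil6/\beta\rceil$. We claim that pointwise
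\begin{equation}\label{point}
H^{3/2}\le A_{N_{j_0}}^{3/2}+\sum_{j<j_0}N_j^{\beta/4}\,\frac{H^2A_{N_j}^{1/2}}{A_{N_{j+1}}}.
\end{equation}
This is clear if $A_{N_{j+1}}\le N_j^{\beta/4}(HA_{N_j})^{1/2}$ for some $j<j_0$. Otherwise, define $y_j$ by $H=N_j^{y_j}A_{N_j}$. Then $y_{j+1}<y_j-\beta/2$ for all $j<j_0$. Since $H\lesssim R^2A_R$, we have $y_0\le3$. Thus $y_{j_0}<0$, and \eqref{point} follows.

Apply Proposition \ref{dec}(a) with $Z=N_{j+1}$, $\e=\beta/2$ and $\mu=A_{N_j}^{1/2}(1+|t|/R)^{-10}$. Since $\mu\lesssim\mu*W_{N_j}$ and $A_Z*W_{N_j}\sim A_{N_j}$, we have $\int A_Z\mu\lesssim\int A_{N_j}\mu$. So the integral over $|t|\le R$ of the $j$th term in \eqref{point} is
$$\lesssim\iota^{-C}N_j^{\beta/2}\int A_{N_j}^{3/2}(1+|t|/R)^{-10}\lessapprox\iota^{-C}R^\Gamma N_j^{-\beta/2}\|f\|_3^3,$$
by Lemma \ref{basic}(b) and \eqref{Gamma}. The first term in \eqref{point} obeys the same bound with $j=j_0$. Hence, for some $c,C>0$ depending only on $\beta$,
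\begin{equation}\label{broad}
\int_{|t|\le R}\int|u_1u_2|^{3/2}\lessapprox\iota^{-C}R^{\Gamma-c}\|f\|_3^3 .
\end{equation}

\step{Step 2: families with no transverse pair.}
Let $\iota=\rho^{d+2}$, with $\rho$ small. Let $\mathcal C$ be a family of grid $\iota$-squares meeting $U$, no two of which are $\iota$-transverse. We claim that their centers are covered by $O(\log(1/\rho))$ members of $\cF_\rho$.

For any two centers $\xi,\xi'$, there is a vector $n$, null at $\xi$ or at $\xi'$, with $|\partial_n\vp(\xi)-\partial_n\vp(\xi')|\lesssim\iota$. By averaging, some center plays the role of the null point for at least half of the others. So there are $n$ and $c$ such that $|\partial_n\vp-c|\lesssim\iota$ at a quarter of all the centers.

Among these centers, the ones with $|\partial_n^2\vp|\le\rho^d$ lie in $Y(n,c)$. The others lie in a single disc of radius $\rho$. Indeed, for two of them at distance at least $\rho$, the normal to $\nabla\vp(\xi)-\nabla\vp(\xi')$ would be within $O(\rho^{d+1})$ of $\pm n$, making their squares transverse. By Lemma \ref{flat}, $O(1)$ members of $\cF_\rho$ cover a quarter of the centers. Removing these and repeating proves the claim.

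\step{Step 3: the broad-narrow argument.}
Let $u=Ef$, and let $u_\tau=E(f1_\tau)$ for each $\iota$-square $\tau$. Given a point $z$, let $\mathcal C$ consist of the $\tau$ with $|u_\tau(z)|\ge c\iota^2|u(z)|$. For small $c$, the sum of $|u_\tau(z)|$ over the remaining squares is at most $|u(z)|/2$.

If $\mathcal C$ has no transverse pair, apply inclusion-exclusion to the cover from Step 2. For a set $\sigma$, let $u_\sigma$ be the sum of the $u_\tau$ with $\tau$ centered in $\sigma$. Let $\sigma$ run over the nonempty intersections of members of $\cF_\rho$. Each involves $O(1)$ members, and these intersections have bounded overlap. In all cases we obtain
$$|u(z)|^3\lesssim(\log(1/\rho))^C\sum_\sigma|u_\sigma(z)|^3+\iota^{-6}\sum_{\tau,\tau'\text{ transverse}}|u_\tau u_{\tau'}(z)|^{3/2}.$$
By \eqref{resc} and \eqref{broad}, the integral over $|t|\le R$ is $\lessapprox(\rho^\Gamma+\iota^{-C}R^{-c})R^\Gamma\|f\|_3^3$. Take $\rho$ to be a sufficiently small negative power of $R$.
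\end{proof}

\section{Transference to elliptic waves}\label{sec4}

\subsection{Consequences of the two inputs}

\begin{lemma}\label{mass}
Let $s\ge2$. Let $g_\nu$ be finitely many functions with spectra in $B(0,s)\subset\R^2$, and let $s^{-1}\le|\kappa_\nu|\lesssim1$. Then
$$\int_{|t|\le s}\Big\|\sum_\nu|e^{it\kappa_\nu|D|^2/2}g_\nu|^2\Big\|_{3/2}^{3/2}dt\lesssim_\e s^{1+\e}\Big\|\sum_\nu|g_\nu|^2\Big\|_{3/2}^{3/2}.$$
\end{lemma}

\begin{proof}
By splitting the sum and conjugating, we may assume $\kappa_\nu>0$. Let $\lambda=s^{10}$. Rescale Theorem \ref{LS} and sum over dyadic time intervals; very short times are trivial. For $F$ on $\R^3$ with spectrum in $B(0,Cs^{11})$, this gives
$$\int_{|t|\le s}\|e^{i\lambda t|D|}F\|_3^3\,dt\lesssim_\e s^{1+\e}\|F\|_3^3 .$$
By Khintchine's inequality, the same holds for $\ell^2$-valued $F$. Apply this to $F_\nu(x,y)=g_\nu(x)\psi(y)e^{i\lambda y/\kappa_\nu}$, where $\psi\ne0$ is a Schwartz function with spectrum in $[-1,1]$. For $|\xi|\le2s$, $|\zeta|\le2$ and $|t|\le s$,
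$$\lambda t\,|(\xi,\lambda/\kappa_\nu+\zeta)|=\lambda t(\lambda/\kappa_\nu+\zeta)+t\kappa_\nu|\xi|^2/2+O(1).$$
The error has bounded derivatives in $(\xi/s,\zeta)$. Removing it is a convolution with a kernel dominated by one function $k$, with $\|k\|_1\lesssim1$, independent of $\nu$ and $t$. Thus
$$|e^{it\kappa_\nu|D|^2/2}g_\nu(x)|\,|\psi(y+\lambda t)|\le\big(k*|e^{i\lambda t|D|}F_\nu|\big)(x,y),$$
and Minkowski's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{wK}
Consider $\delta^{-O(1)}$ tubes in each unit ball, of the form $T=\{|t|\le1,\ |x-x_T-tv_T|\le\delta\}$ with $|v_T|\lesssim1$, and weights $p_T\in[0,1]$. Assume that for every ellipse $\cE\supset B(0,\delta)$ and all $x_0,v_0$,
$$\sum_{x_T\in x_0+\cE,\ v_T\in v_0+\cE}p_T\lesssim\delta^{-2}|\cE| .$$
For every $\e>0$ there is $\eta>0$ such that the set $X=\{\sum p_T1_T>\delta^{-\e}\}$ satisfies $\sum p_T|T\cap X|\lesssim\delta^\eta\sum p_T|T|$.
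\end{lemma}

\begin{proof}
Group the tubes according to the unit square containing $x_T$. Each point meets $O(1)$ groups, so it suffices to treat one group. Let $m=\sum p_T$. Then $|X|\lesssim\delta^{2+\e}m$, and $m\ge\delta^{-\e}$ unless $X$ is empty.

If the conclusion fails, the tubes with $|T\cap X|\ge\delta^\eta|T|$ have total weight at least $\delta^\eta m$. Select each of them independently with probability $p_T$. We use Chernoff's inequality and a union bound over $\delta^{-O(1)}$ representative triples $(\cE,x_0,v_0)$. With positive probability we select $\gtrsim\delta^\eta m$ tubes, of which $O(\delta^{-2}|\cE|\log(1/\delta))$ satisfy any one condition $x_T\in x_0+\cE$, $v_T\in v_0+\cE$.

Let $\mathcal K$ be a convex set containing a tube, with slices $\mathcal K_t$. Then $|\mathcal K|\gtrsim|\mathcal K_0|$ and $\mathcal K_1-\mathcal K_1\subset2(\mathcal K_0-\mathcal K_0)$. So the tubes in $\mathcal K$ satisfy one such condition, with $|\cE|\lesssim|\mathcal K|$. After a bounded rescaling, Theorem \ref{Kak} applies and gives $|X|\gtrsim\delta^{2+\e/2+\eta}m$. This is a contradiction for small $\eta$.
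\end{proof}

\subsection{The transferred estimate}
Let $r$ be large and $1\le N\le r^{1/8}$. Put
$$s=Nr,\qquad Z=s^{1/2},\qquad L=Nr^{1/2}.$$
A function $w\ge0$ on $\R^4$ has {\bf capacity} at most $h$ if $\int_Pw\le h\ar(P)$ for all $s$-planks $P$. The capacity of a function $g$ on $\R^2$ is that of $|V_sg|^2$.

Let $r'\in\{r,s\}$ and $|t|\le2s$. Integration by parts shows that the kernel of $V_{r'}e^{it\vp(D)}V_s^*$ at $((x',\xi'),(x,\xi))$ is, for every $k$,
\begin{equation}\label{kernel}
O_k\big(1_{|\xi-\xi'|\lesssim r'^{-1/2}}\,(1+|x'-x+t\nabla\vp(\xi)|/Z)^{-k}\big).
\end{equation}
The same bound, with $r'=s$ and $t=0$, holds for $V_s\phi V_s^*$ if $|\phi|\le1$ and $\phi$ has spectrum in $B(0,C/Z)$.

Consider the flow $(x,\xi)\mapsto(x-t\nabla\vp(\xi),\xi)$, translations in $x$, and translations in $\xi$ by $O(1/Z)$. Each maps an $s$-plank into an $s$-plank of comparable area. By \eqref{kernel} and Cauchy--Schwarz, each of the following operations therefore increases capacity by at most a constant factor:
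\begin{itemize}
\item applying $e^{it\vp(D)}$ with $|t|\le2s$;
\item multiplying by a function $\phi$ as above;
\item passing from $|F|^2$ to $V_s^*F$, for $F$ supported in $\R^2\times2U$.
\end{itemize}

Given a unit vector $n$, let $W^n$ be the weight adapted to the rectangle with side $L$ along $n^\perp$ and side $r^{1/2}$ along $n$.

\begin{proposition}\label{transfer}
Let $r^{-1/4}\lesssim\vt<1$. Let $g$ have spectrum in $2U\cap\{|\partial_n^2\vp|\ge\vt\}$, capacity at most $h$, and $\|g\|_2^2\le m$. Then $u(t)=e^{it\vp(D)}g$ satisfies, for every $\e>0$,
$$\int_{|t|\le s}\big\||u(t)|^2*W^n\big\|_{3/2}^{3/2}\,dt\lesssim_\e\vt^{-C_\e}r^\e\,s\,h^{1/2}m .$$
\end{proposition}

\begin{proof}
Write $W=W^n$, $F_u(t)=|u(t)|^2*W$ and $D=F_u*W_Z$. The left side is the cube of a norm of $u$. Split $u=\sum u_\nu$ smoothly, using a grid of rectangles $\nu$ with side $L^{-1}$ along $n^\perp$ and side $r^{-1/2}$ along $n$. By \eqref{orth},
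$$|u_\nu|^2\lesssim|u_\nu|^2*W,\qquad F_u\sim\sum_\nu|u_\nu|^2*W.$$

\step{Step 1: propagation from any time.}
Let $v$ be any solution whose spectrum lies within $O(1/Z)$ of that of $u$. We claim that for $|t_0|\le s$,
\begin{equation}\label{prop}
\int_{|t|\le s}\|F_v(t)\|_{3/2}^{3/2}\,dt\lesssim_\e r^\e s\,\|F_v(t_0)\|_{3/2}^{3/2}.
\end{equation}
Let $\xi_\nu$ be the center of $\nu$ and $\kappa_\nu=\partial_n^2\vp(\xi_\nu)$, so $|\kappa_\nu|\gtrsim\vt$. The quantities $sL^{-2}$, $sL^{-1}r^{-1/2}$ and $sr^{-3/2}$ are all at most $1$. Hence, for $\xi_\nu+\zeta$ in a bounded dilate of $\nu$ and $|t|\le2s$,
$$t\vp(\xi_\nu+\zeta)=t\big(\vp(\xi_\nu)+\nabla\vp(\xi_\nu)\cdot\zeta+\tfrac12\kappa_\nu|\zeta|^2\big)+O(1),$$
where the error is a symbol adapted to $\nu$. Up to a constant, the bracket equals $\frac12\kappa_\nu|\xi'_\nu+\zeta|^2$, with $\xi'_\nu=\nabla\vp(\xi_\nu)/\kappa_\nu$. So the elliptic waves
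$$\tilde v_\nu(t)=e^{i(t-t_0)\kappa_\nu|D|^2/2}\big(e^{ix\cdot(\xi'_\nu-\xi_\nu)}v_\nu(t_0)\big)$$
satisfy $|v_\nu(t)|^2\lesssim|\tilde v_\nu(t)|^2*W$. At time $t_0$ we have $\sum|\tilde v_\nu|^2\lesssim F_v$. Now \eqref{prop} follows from Lemma \ref{mass}.

It remains to find a time $t_0$ at which most of $u$ has small $F_u$.

\step{Step 2: $F_u$ is usually not much larger than $D$.}
By Cauchy--Schwarz,
$$F_u^2\lesssim\Big(\sum_\nu\frac{|u_\nu|^4}{A_Zu_\nu}*W\Big)\Big(\sum_\nu A_Zu_\nu*W\Big)\sim D\sum_\nu\frac{|u_\nu|^4}{A_Zu_\nu}*W .$$
Apply Proposition \ref{dec}(b) to each $u_\nu$, with $\mu=(1+|t|/s)^{-10}$. This gives
\begin{equation}\label{flatness}
\int_{|t|\le s}\int\frac{F_u^2}{D}\lesssim_\e\vt^{-C_\e}r^\e sm .
\end{equation}

\step{Step 3: $D$ is usually not much larger than $h$.}
Partition $\R^4$ into products $T$ of a $Z$-square and a $Z^{-1}$-square, with centers $(x_T,\xi_T)$. Put $w_T=\int_T|V_sg|^2$, so that $w_T\lesssim hZ^2$. Let
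$$\mathcal M(x,t)=\sum_Tw_TZ^{-2}1_{|x-x_T+t\nabla\vp(\xi_T)|\le Z}.$$
By \eqref{kernel}, $A_Zu\lesssim\mathcal M*W_Z$ for $|t|\le s$, and thus $D\lesssim\mathcal M*W_Z*W$.

Shrink space-time by the factor $s$, and apply Lemma \ref{wK} with $\delta=1/Z$ and $p_T=cw_T/(hZ^2)$. Its hypothesis is the capacity bound. For some $\eta=\eta(\e)>0$ we get $\int_{|t|\le s}\int(\mathcal M-r^\e h)_+\lesssim r^{-\eta}sm$. By Jensen's inequality, with $h'=Cr^\e h$,
\begin{equation}\label{high}
\int_{|t|\le s}\int_{D>h'}D\lesssim r^{-\eta}sm .
\end{equation}

\step{Step 4: splitting and iterating.}
By \eqref{flatness} and \eqref{high}, there is $t_0\in[-s,s]$ such that at time $t_0$
$$\int\frac{F_u^2}D\lesssim\vt^{-C_\e}r^\e m,\qquad\int_{X^c}D\lesssim r^{-\eta}m,\qquad\text{where }X=\{D\le h'\}.$$
Let $\psi$ be an even Schwartz probability density adapted to the rectangle with side $L$ along $n^\perp$ and side $Z$ along $n$, with spectrum in the dual rectangle. Put $\phi=1_X*\psi$. Write $u=v+u'$, where $v$ and $u'$ are the solutions equal to $\phi u(t_0)$ and $(1-\phi)u(t_0)$ at time $t_0$.

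Measure distances in units of the $L\times Z$ rectangle. Away from $X$, the function $\phi$ decays rapidly while $D$ grows at most polynomially. So $\sup_q\phi^4\cdot\sup_qD\lesssim h'$ for each $q$ in a tiling by $L\times r^{1/2}$ rectangles. The average of $|u(t_0)|^2$ on $q$ is $\lesssim\inf_qF_u$. Hence, at time $t_0$,
$$\int F_v^2\lesssim\sum_q|q|\,\sup_q\phi^4\,\inf_qF_u^2\lesssim h'\int\frac{F_u^2}D .$$
Since $\int F_v\lesssim m$, Cauchy--Schwarz gives $\|F_v(t_0)\|_{3/2}^{3/2}\lesssim\vt^{-C_\e}r^\e h^{1/2}m$. By \eqref{prop}, $v$ satisfies the desired estimate, with $2\e$ in place of $\e$.

As for $u'$, we use $\psi\lesssim W*W_Z$ to get
$$\|u'(t_0)\|_2^2\le\int(1_{X^c}*\psi)|u(t_0)|^2\lesssim\int_{X^c}D\lesssim r^{-\eta}m .$$
Moreover, $u'(0)$ has capacity $O(h)$, and its spectrum has grown by only $O(1/Z)$. We may therefore repeat the argument with $u'$. After $\lceil10/\eta\rceil$ rounds, the remainder has mass $O(r^{-10}m)$ and capacity $O(h)$. Its squared modulus is then $\lesssim Z^2\sup\mathcal M\lesssim s^2h$, so its contribution is $O(s^2h^{1/2}r^{-10}m)$.
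\end{proof}

\begin{remark}
For the hyperbolic paraboloid one may take $d=2$, and then all the $\kappa_\nu$ are equal. In that case Lemma \ref{mass} also follows from the Schr\"odinger local smoothing estimate in \cite{O2}. The wave equation is needed only because $\kappa_\nu$ varies on a general surface.
\end{remark}

\section{Restriction estimates}

\subsection{From one time scale to the next}
Let $c_0>0$, let $R$ be large, and let $R^{c_0}\le r\le R^{1-\beta/2}$. Put $N=r^{\beta/10}$, so that $s=Nr\le R$. Let $\vt=\rho^d$, where $N^{-1/2}\le\vt\ll1$. We sort the $r$-planks into four families.
\begin{itemize}
\item $\cP_1$ consists of the planks with $b\ge Nr^{-1/2}$.
\item $\cP_2$ consists of the planks with $a\le Nr^{-1/2}$.
\item Every other plank $P$ is cut in two. The part where $|\partial_{n_P}^2\vp(\xi)|>\vt$ goes to $\cP_3$, and the rest goes to $\cP_4$.
\end{itemize}
Lemma \ref{rescale} handles $\cP_2$ and $\cP_4$. We compare $\cP_1$ and $\cP_3$ with planks at scale $s$.

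Call an $s$-plank \emph{minimal} if $\cE=B(0,s^{-1/2})$. Let $\cP^\sharp$ consist of all $s$-planks, together with a second copy of each minimal one, whose area is declared to be $s^{-2\beta}$ times its true area. Write $\Phi^\sharp(g)=\Phi_{\cP^\sharp}(|V_sg|^2)$. By \eqref{Gamma}, Lemma \ref{rescale}(a) and $\Gamma>2\beta$,
\begin{equation}\label{sharp}
\int_{|t|\le R}\Phi^\sharp(Ef(t))\,dt\lessapprox\big(R^\Gamma s^{-\beta}+s^\beta(R/s)^\Gamma\big)\|f\|_3^3\lesssim R^\Gamma s^{-\beta}\|f\|_3^3 .
\end{equation}

\begin{proposition}\label{next}
Let $u=Ef$. For $i=1,3$, every $t_0$ and every $\e>0$,
$$\int_{|t-t_0|\le s}\Phi_{\cP_i}(|V_ru(t)|^2)\,dt\lesssim_\e\vt^{-C_\e}R^\e s\,\big(\Phi^\sharp(u(t_0))+R^{-10}\|f\|_2^3\big).$$
\end{proposition}

\begin{proof}
We may assume $t_0=0$ and $\|u(0)\|_2=1$. Let $w=|V_su(0)|^2$. For $\Omega\subset\R^4$ write $w(\Omega)=\int_\Omega w$ and
$$u_\Omega(t)=e^{it\vp(D)}V_s^*(1_\Omega V_su(0)).$$
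Then $u_\Omega$ is additive in $\Omega$, and $\|u_\Omega(t)\|_2^2\le w(\Omega)$.

\step{Step 1: decomposition by capacity.}
Let $h$ run through the dyadic numbers from $1$ down to about $R^{-20}$. At stage $h$, as long as the remaining part of some $P\in\cP^\sharp$ has mass greater than $h\ar(P)/2$, remove that part. Let $\Omega_h$ be the union of the sets removed at this stage. Then
\begin{equation}\label{atom}
w(\Omega_h\cap P)\le h\ar(P)\qquad\text{for all }P\in\cP^\sharp,
\end{equation}
and $h^{1/2}w(\Omega_h)\lesssim\Phi^\sharp(u(0))$ by the definition of $\Phi^\sharp$. The final remainder satisfies \eqref{atom} with $h\sim R^{-20}$.

There are $O(\log R)$ pieces. So it suffices to fix one piece $\Omega$, with parameter $h$ and mass $m=w(\Omega)$, and prove
\begin{equation}\label{goal}
\int_{|t|\le s}\Phi_{\cP_i}(|V_ru_\Omega(t)|^2)\,dt\lesssim_\e\vt^{-C_\e}R^\e s\,h^{1/2}m .
\end{equation}
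Note that $u_{\Omega'}(0)$ has capacity $O(h)$ for every $\Omega'\subset\Omega$.

\step{Step 2: the family $\cP_1$.}
Choose $n$ with $|\partial_n^2\vp|\gtrsim1$ on $10U$. For planks in $\cP_1$, the ellipse $r\cE$ contains $B(0,L)$. So \eqref{goal} follows from Lemma \ref{basic}(a) and Proposition \ref{transfer}.

\step{Step 3: assigning a direction to each packet.}
We turn to $\cP_3$. Since $\nabla\vp$ is bounded, a plank with $a\gg1$ may be replaced by $O(a)$ planks with $a\sim1$ and the same $b$ and $n_P$. By H\"older's inequality, this does not decrease $\Phi$ by more than a constant factor. At the cost of $O((\log R)^2)$, we may then fix dyadic values of $a$ and $b$.

Take a $1/N$-net of directions $n$. Let $\cP_{3,n}$ contain the members of $\cP_3$ with $n_P$ within $1/N$ of $n$. For these planks, $Cr\cE$ contains the rectangle to which $W^n$ is adapted.

Fix a tiny $\e'>0$. In the rest of this proof, $\lessapprox$ hides powers $R^{O(\e')}$. Call an $s$-plank with semi-axes $R^{\e'}a$ and $R^{\e'}b$ a \emph{parent}. By \eqref{kernel}, for each $P\in\cP_{3,n}$ and $|t|\le s$ there is a parent $P^*$, with the same axes, such that
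\begin{equation}\label{parent}
\int_P|V_ru_{\Omega'}(t)|^2\lesssim w(\Omega'\cap P^*)+R^{-100}\qquad\text{for all }\Omega'\subset\Omega .
\end{equation}

Put $m_0=N^5hs^{2-\beta}ab$. Greedily choose disjoint sets $G_k\subset\Omega$, each contained in a parent $P_k$ and with $w(G_k)\ge m_0$. When no further choice is possible, the rest of $\Omega$ has mass less than $m_0$ in every parent. Let $G^n$ be the union of those $G_k$ for which $n_{P_k}$ is within $10/N$ of $n$. Then $\sum_nw(G^n)\lesssim m$.

We claim that every parent $P^*$ with $n_{P^*}$ within $1/N$ of $n$ satisfies
\begin{equation}\label{light}
w\big((\Omega\setminus G^n)\cap P^*\big)\lessapprox m_0 .
\end{equation}
The parents that meet $P^*$ lie in one round $s$-plank of radius $O(R^{\e'}a)$. By \eqref{atom}, the number of sets $G_k$ meeting $P^*$ is therefore $\lessapprox hs^2a^2/m_0$.

If $G_k$ is not part of $G^n$, the axes of $P_k$ and $P^*$ make an angle of at least $1/N$. Their intersection then lies in a round $s$-plank of radius
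$$\lessapprox Nb\lesssim N^{5/2}s^{-1/2}.$$
This is covered by $\lessapprox N^{10}$ minimal planks. By \eqref{atom} for their second copies, each of these carries mass $\lesssim hs^{1-2\beta}$ from $\Omega$. So the left side of \eqref{light} is
$$\lessapprox m_0+N^{10}h^2s^{3-2\beta}a^2/m_0\lesssim m_0,$$
where we used $sb^2\ge1$. This proves the claim.

\step{Step 4: the family $\cP_3$.}
For each $n$, write $u_\Omega=u_{\Omega\setminus G^n}+u_{G^n}$. By \eqref{parent} and \eqref{light}, the first function has mass
$$\lessapprox m_0\sim N^7s^{-\beta}h\ar(P)$$
in each $P\in\cP_{3,n}$. Its total mass is at most $m$. Hence, for $|t|\le s$,
$$\sum_n\Phi_{\cP_{3,n}}(|V_ru_{\Omega\setminus G^n}(t)|^2)\lessapprox N\,(N^7s^{-\beta}h)^{1/2}m\le h^{1/2}m,$$
by the choice $N=r^{\beta/10}$.

In $u_{G^n}$ we may discard the part of $G^n$ where $|\partial_n^2\vp(\xi)|<\vt/2$. Indeed, since $N^{-1}+r^{-1/2}\ll\vt$, the $V_r$ transform of this part vanishes on every member of $\cP_{3,n}$. What is left has spectrum in $\{|\partial_n^2\vp|\ge\vt/4\}$. By Lemma \ref{basic}(a) and Proposition \ref{transfer},
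$$\int_{|t|\le s}\Phi_{\cP_{3,n}}(|V_ru_{G^n}(t)|^2)\,dt\lesssim_\e\vt^{-C_\e}R^\e s\,h^{1/2}w(G^n).$$
Summing over $n$ proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Let $\mathcal I(r)=\int_{|t|\le R}\Phi_r(Ef(t))\,dt$, where $\|f\|_3=1$ and $R$ is large. We show that
\begin{equation}\label{better}
\mathcal I(r)\lesssim R^{\Gamma-c}r^{-\beta}\qquad(1\le r\le R)
\end{equation}
for some $c>0$ independent of $\Lambda$. Let $c_0=c_1/2$, with $c_1$ from Proposition \ref{gain}.

\step{Case 1: $r\le R^{c_0}$.}
Lemma \ref{basic}(a) and Proposition \ref{gain} give $\mathcal I(r)\lesssim R^{\Gamma-c_1}\le R^{\Gamma-c_0}r^{-\beta}$.

\step{Case 2: $r\ge R^{1-\beta/2}$.}
Lemma \ref{basic}(c) gives $\mathcal I(r)\lesssim R^{\beta/2}\le R^{\Gamma-\beta/2}r^{-\beta}$, because $\Gamma>2\beta$.

\step{Case 3: $R^{c_0}<r<R^{1-\beta/2}$.}
We estimate the four families separately.

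For $\cP_1$ and $\cP_3$, cover $[-R,R]$ by boundedly overlapping subintervals of length $s$. On each of them, average Proposition \ref{next} over $t_0$. By \eqref{sharp}, the contribution is $\lessapprox\vt^{-C_\e}R^{\Gamma+\e}s^{-\beta}$.

By Lemma \ref{rescale}(a), the family $\cP_2$ contributes $\lessapprox(N^2R/r)^\Gamma\le R^\Gamma r^{-3\beta/2}$. Lemma \ref{rescale}(b) applies to $\cP_4$, since $Nr^{-1/2}\le\vt$ and $\rho^{-1/2}\le N$. Altogether,
$$\mathcal I(r)\lessapprox R^\Gamma r^{-\beta}\big(\vt^{-C_\e}R^\e N^{-\beta}+r^{-\beta/2}+\rho^\beta\big).$$
Choose $\e=c_0\beta^2/40$, so that $N^\beta\ge R^{4\e}$. Then take $\rho=R^{-\eta}$, with $\eta>0$ so small that $\vt^{-C_\e}\le R^\e$ and $\vt\ge N^{-1/2}$. The bracket is bounded by a fixed negative power of $R$.

\medskip
This proves \eqref{better}, which contradicts the definition of $\Gamma$. Hence $\Gamma\le2\beta$. Now take $r=1$ in \eqref{Gamma} and use Lemma \ref{basic}(b). Since $\beta$ is arbitrarily small, Theorem \ref{local} follows. \qed

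\subsection{Proof of Theorem \ref{main}}
We may assume that $S$ is the graph of a smooth function $\vp$ with $\det D^2\vp<0$. Fix $d$, and cut the domain into $O(R^{2/d})$ squares $\tau$ of side $R^{-1/d}$. On $\tau$, the function $\vp$ differs by $O(1/R)$ from its Taylor polynomial $\vp_\tau$ of degree $d$. For large $R$, the pairs $(\vp_\tau,f1_\tau)$ are admissible with a uniform constant. We have
$$E_\vp(f1_\tau)(x,t)=\sum_{k\ge0}\frac{(it)^k}{k!}\,E_{\vp_\tau}\big((\vp-\vp_\tau)^kf1_\tau\big)(x,t).$$
Apply Theorem \ref{local} to each term and sum over $k$ and $\tau$. This gives $\|E_\vp f\|_{L^3(B_R)}\lesssim R^{2/d+\e}\|f\|_3$. As $d$ is arbitrary,
$$\|\widehat{fd\sigma}\|_{L^3(B_R)}\lesssim_\e R^\e\|f\|_{L^3(S)}\qquad\text{for all }\e>0 .$$
For surfaces with nonvanishing curvature, this local estimate implies \eqref{ext} for all $q=p>3$. This is Tao's $\e$-removal lemma \cite[Theorem 1.2]{Tao}, in the form given in \cite[Theorem 5.3]{Kim}. Interpolation with the trivial $L^1\to L^\infty$ bound, followed by H\"older's inequality on $S$, gives the whole range $p>3$, $p>2q'$. \qed

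\end{document}
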